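\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
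\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\capp}{\operatorname{Cap}}

\title{The Phase Transition for Real-Time Signal Recovery\\
in a Time Series of Wigner Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A weak rank-one signal leaves no outlier in the spectrum of a single Wigner matrix, but it may be recoverable from a time series of such matrices if its direction persists. We determine when this is possible in real time, that is, for a procedure that records $o(n^2)$ bits of each $n\times n$ matrix and is otherwise unrestricted. The noise is Gaussian, each matrix is individually weak, and the coordinates of the signal follow an arbitrary finite-valued, geometrically mixing process with autocorrelations $\rho_k$. For signal strength $s$, the phase transition occurs at $s^2\sum_{k\ge0}\rho_k^2=1$. For all but countably many $s$, the best possible accuracy is the first stable fixed point of a scalar filtering equation. A filter with $O(n\log^3n)$ bits attains it, and no procedure recording $cn^2$ bits per matrix does better before an exponentially long time has passed. Message passing is therefore optimal in a class of algorithms limited only by memory, even when better fixed points exist. The proof rests on a new Gaussian comparison inequality. As an application, we show that the delay of a low-memory monitor with an exponentially small false alarm rate changes from polynomial to logarithmic at the transition.
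\end{abstract}

\section{Introduction}\label{s:i}

This paper concerns a stream of $n\times n$ deformed Wigner matrices
\begin{equation}\label{e:model}
\bM_t=s\,\bx_t\bx_t^\top+\bW_t/\sqrt n,\qquad t=1,2,\ldots,
\end{equation}
where $\bW_t$ is noise, $s$ is the signal strength and $\bx_t$ is an unknown direction of length close to one. \citet{DKKL} proposed to monitor such a stream for the moment at which the signal becomes detectable. They define detectability through the largest eigenvalue of a single matrix, which places the transition at $s=1$, and their detector keeps one number from each matrix.

If $\bx_t$ is correlated over time, a much weaker signal can be extracted by storing several matrices and analyzing them jointly. This takes $n^2$ numbers or more, which is what a real-time method for a large network has to avoid. We therefore ask the question that underlies the monitoring problem. \emph{When can any real-time procedure recover the signal, and how accurately?}

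\medskip
\noindent\textbf{Deformed Wigner matrices}
For a single matrix with noise of unit variance, the largest eigenvalue separates from the bulk exactly when $s>1$. This is the BBP transition \citep{BBP,FP}. If the coordinates of the signal have a known distribution, the estimation problem is governed by a scalar fixed point equation, called state evolution. Approximate message passing (AMP) reaches its first stable fixed point, while the Bayes estimator may correspond to a better one \citep{LM}. A central conjecture of the field is that no efficient algorithm improves on AMP, see \citet{LKZ}. With efficiency measured by running time, a proof is out of reach. We prove the analogous statement for the stream \eqref{e:model}, with efficiency measured by memory.

\medskip
\noindent\textbf{Statistical model}
The matrices $\bW_t$ are independent and Gaussian. The $n$ coordinates of $(\sqrt n\,\bx_t)_t$ are independent copies of a stationary process $(\xi_t)_t$ with mean zero, variance one and autocorrelations $\rho_k=\E[\xi_0\xi_k]$. In a network, $\xi_t$ is the hidden state of a node at time $t$.

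An \emph{$S$-bit procedure} operates as follows. At time $t$ it has access to the whole matrix $\bM_t$, to its earlier records $m_{<t}=(m_1,\ldots,m_{t-1})$ and to independent random numbers. From these it computes a unit vector $\widehat\bx_t$ and a new record $m_t\in\{0,1\}^S$. The matrix $\bM_t$ is then lost. The computations are arbitrary measurable maps, which may depend on $t$ and on all parameters of the model. Records are never erased, so every algorithm with $S$ bits of memory between time points is a special case. Accuracy is measured by the \emph{overlap} $\ip{\widehat\bx_t}{\bx_t}^2$. Asymptotics refer to $n\to\infty$.

\medskip
\noindent\textbf{Main contributions}
The first three results below hold when each matrix is individually weak, in the sense of Assumption~\ref{a:weak}. For a $\pm1$ signal this means $s\le1$.
\begin{enumerate}
\item We locate the real-time phase transition at $\kappa(s)=1$, where
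\begin{equation}\label{e:kappa}
\kappa(s):=s^2\sum_{k=0}^\infty\rho_k^2 .
\end{equation}
For $\rho_k=\rho^k$ this is the circle $s^2+\rho^2=1$. Spectral methods that store whole matrices succeed once the corresponding sum over all $k\in\Z$ exceeds one. Between the two thresholds, quadratic memory is necessary.
\item We find the optimal overlap. It is attained by a filter with nearly linear memory, and it cannot be exceeded with $cn^2$ bits per matrix for a time $e^{cn}$. This remains true when state evolution has a better fixed point, as happens for sparse signals. No hardness conjecture is used.
\item We show that $\kappa(s)=1$ is also the transition for monitoring with an exponentially small false alarm rate.
\item Our main tool is a comparison inequality that holds for every distribution of the signal vector. It replaces a deformed Wigner matrix, of which only $o(n^2)$ bits are kept, by $n$ scalar Gaussian observations.
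\end{enumerate}

Section~\ref{s:lit} discusses earlier work. Section~\ref{s:mt} contains the filter and the results, and Section~\ref{s:ex} treats two examples. All proofs are in the Supplement, Section~\ref{s:p}.

\section{Related research}\label{s:lit}

\noindent\textbf{Monitoring and tracking}
\citet{DKKL} prove that a self-normalized detector built from largest eigenvalues has the correct level and is consistent against $s>1$. They allow non-Gaussian and temporally dependent noise, which we do not, but they do not study optimality. The detectability threshold for networks with drifting communities, when all data are available, was predicted by \citet{Gh}. For a fixed number of Gaussian matrices with correlated signals, the sharp spectral threshold is proved by \citet{YSL}.

Particular low-memory methods for a static signal have been analyzed by \citet{MCJ}, \citet{WL} and \citet{Dey}. The last paper finds the sharp transition of Oja's algorithm. The second stage of our filter is a time series version of the mini-batch AMP of \citet{Ma}. These works do not bound the performance of arbitrary low-memory algorithms.

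\medskip
\noindent\textbf{Lower bounds}
AMP is known to be optimal among first order methods with a bounded number of iterations \citep{CMW,MWu}, and among polynomials of bounded degree \citep{MWe}. \citet{SER} prove lower bounds for algorithms that use matrix--vector products. All these results restrict the form of the algorithm. A second line of work restricts only memory. It includes \citet{Raz} on parities, \citet{SSV} and \citet{OAI} on linear regression, \citet{DH} on tensor PCA, and \citet{Garg} on planted structures. These papers give orders of magnitude for sample sizes. Our result restricts only memory and identifies the limiting error exactly. We know of no earlier work that does so for a drifting signal with a general coordinate law.

\medskip
\noindent\textbf{Spin glass theory}
The comparison inequality uses the interpolation of \citet{Gu}, applied to copies of the signal with constrained overlaps as in \citet{Ta}. The idea that many such copies make an estimate uniform over a very large family of sets is due to \citet{Su}; see also \citet{CPS}. Lemma~\ref{l:loc} is an elementary relative of the measure decompositions of \citet{El}. Our contribution is to turn these ideas into a comparison of statistical experiments, with an error small enough to be iterated along a time series.

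\section{Recovering the signal in real time}\label{s:mt}

\subsection{Notation and mathematical preliminaries}

We write $|\cdot|$ for the Euclidean norm and for the total mass of a measure. A GOE matrix is symmetric with independent centered Gaussian entries, of variance one above the diagonal and two on it.

\begin{assumption}\label{a:model}
The process $(\xi_t)_{t\in\Z}$ is strictly stationary, takes values in a finite set $\mathcal A\subset[-B,B]$, and satisfies $\E\xi_t=0$ and $\E\xi_t^2=1$. It is $\phi$-mixing with geometrically decreasing coefficients $\phi(r)$. The coordinates of $(\sqrt n\,\bx_t)_{t\in\Z}$ are independent copies of $(\xi_t)_{t\in\Z}$. The $\bW_t$ are independent GOE matrices, independent of the signal.
\end{assumption}

Thus $B\ge1$, and $\bx_t$ lies in the finite set $\cX=(\mathcal A/\sqrt n)^n$, whose elements have length at most $B$. Mixing enters through the bound $|\E[U\mid\xi_{\le0}]-\E U|\le2\phi(r)\|U\|_\infty$ for functions $U$ of $(\xi_t)_{t\ge r}$, where $\xi_{\le0}=(\xi_t)_{t\le0}$.

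\begin{assumption}\label{a:weak}
The signal strength satisfies $0<sB\le1$.
\end{assumption}

Some condition of this kind is needed for a threshold that depends only on $\kappa(s)$. Our procedures have unlimited computing power, and exhaustive search recovers a sufficiently sparse signal from one matrix even when $s<1$ \citep{LM}.

\medskip
\noindent\textbf{The scalar filtering problem}
Let the $z_t$ be independent standard normal variables, independent of $(\xi_t)_t$. An \emph{observation of level $q$} at time $t$ is
\[
y_t(q)=s\sqrt q\,\xi_t+z_t,\qquad\text{or in vector form}\qquad
\by_t(q)=s\sqrt{nq}\,\bx_t+\bz_t .
\]
The accuracy of the optimal causal filter for such observations is
\begin{equation}\label{e:F}
F(q)=\E\Big[\E\big[\xi_0\mid y_t(q),\ t\le0\big]^2\Big].
\end{equation}
We describe the first stable fixed point of $F$ by the two numbers
\[
q_-=\inf\{q>0:F(q)\le q\},\qquad q_+=\inf\{q>0:F(q)<q\}.
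\]
Clearly $q_-\le q_+\le1$. They differ only if $F$ touches the diagonal before crossing it. We also need two versions of \eqref{e:F} with a window of length $K$, past level $p$ and present level $q$:
\begin{align*}
\Gamma_K^-(p,q)&=\E\Big[\E\big[\xi_K\mid y_1(p),\ldots,y_{K-1}(p),y_K(q)\big]^2\Big],\\
\Gamma_K^+(p,q)&=\E\Big[\E\big[\xi_K\mid \xi_{\le0},\,y_1(p),\ldots,y_{K-1}(p),y_K(q)\big]^2\Big].
\end{align*}

\begin{lemma}\label{l:F}
Under Assumption~\ref{a:model}, the following statements hold.
\begin{enumerate}
\item[(a)] The functions $\Gamma_K^\pm$ are continuous, and for $q\le q'$,
\[
0\le\Gamma_K^\pm(p,q')-\Gamma_K^\pm(p,q)\le s^2B^2(q'-q).
\]
\item[(b)] For $q>0$, we have $\Gamma_K^-(q,q)\uparrow F(q)$ as $K\to\infty$, and $\inf_K\Gamma_K^+(q,q)=F(q)$.
\item[(c)] Let $q\downarrow0$. For fixed $K$, $\Gamma_K^-(q,q)/q\to s^2\sum_{k=0}^{K-1}\rho_k^2$. For $K=\lceil C\log(1/q)\rceil$ with a large enough constant $C$, $\Gamma_K^+(q,q)\le(\kappa(s)+o(1))q$.
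\end{enumerate}
\end{lemma}

\subsection{Statistical methodology}\label{ss:meth}

Suppose that a unit vector $\bu$ with $\ip{\bu}{\bx_t}=\sqrt q$ is known when $\bM_t$ arrives. Then
\[
\sqrt n\,\bM_t\bu=s\sqrt{nq}\,\bx_t+\bW_t\bu
\]
is essentially an observation of level $q$, and it consists of only $n$ numbers. Filtering such observations coordinate by coordinate gives a vector with overlap $F(q)$. This explains the equation $q=F(q)$. It also explains why the sum in \eqref{e:kappa} is one-sided: a direction learned after time $t$ can no longer be multiplied by $\bM_t$.

Let $\kappa(s)>1$. A \emph{run} of the filter has two stages.

\medskip
\noindent\textbf{Acquisition}
Since $s\le1$ and $s^2\sum_{k\ge1}\rho_k^2>1-s^2$, we can fix $K_0$ and $\ell_0$ such that
\begin{equation}\label{e:sigma}
\sigma^2:=\sum_{k=1}^{K_0}\rho_k^2\cdot\sum_{l=1}^{\ell_0}s^{2l}>1.
\end{equation}
The run starts from independent uniform unit vectors $\bu_{1,1},\ldots,\bu_{K_0,1}$. It then computes the unit vectors
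\begin{equation}\label{e:lanczos}
\bu_{t,l+1}\propto\Pi_{t,l}\bM_t\bu_{t,l}\quad(l\le\ell_0),\qquad
\bu_{t,1}\propto\sum_{k=1}^{K_0}\sum_{l=1}^{\ell_0}\rho_k\,s^l\,\bu_{t-k,l+1}\quad(t>K_0).
\end{equation}
Here $\Pi_{t,l}$ projects onto the orthogonal complement of $\bu_{t,1},\ldots,\bu_{t,l}$, so the first formula is the Lanczos iteration. A favorable start leads to a small positive overlap after $O(\log n)$ steps.

\medskip
\noindent\textbf{Refinement}
For a bounded number of further steps, the run multiplies $\bM_t$ by vectors of coordinatewise posterior means, computed in the scalar problem. The exact recursion is given in Section~\ref{ss:main}.

\medskip
\noindent\textbf{The filter}
At every time point we start $\lceil\log n\rceil$ runs. Among the runs that finish at time $t$, one is selected by a validation step, and its final vector is $\widehat\bx_t$. The filter stores $O(\log^2n)$ vectors with $O(\log n)$ bits per coordinate. It uses $O(\log^2n)$ matrix--vector products per time point.

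\subsection{Theoretical analysis}

We now show that this filter cannot be improved. The first step compares one matrix with one scalar observation vector. The second step propagates the comparison through time.

\medskip
\noindent\textbf{Pure states}
Fix $\eps\in[n^{-1/4},1]$. We call a probability measure $\nu$ on $\cX$ \emph{$q$-pure} if
\begin{equation}\label{e:pure}
\iint\big(\ip{x}{x'}-q\big)^2\,\nu(dx)\,\nu(dx')\le\frac{16B^2}{\eps n}.
\end{equation}
For a finite measure $\lambda$ on $\cX$, the mass of its largest $q$-pure part is
\[
[\lambda]_q=\sup\{c\ge0:\ c\nu\le\lambda\text{ for some $q$-pure }\nu\},
\]
with $\sup\emptyset=0$. The next lemma shows that every measure has a substantial pure part.

\begin{lemma}\label{l:loc}
For every probability measure $\pi$ on $\cX$ there is a probability measure $\nu\le e^{2B^2\eps n}\pi$ whose covariance matrix has operator norm at most $1/(\eps n)$. If $v$ is the mean of $\nu$ and $q=\lceil n|v|^2\rceil/n$, then $\nu$ is $q$-pure. So is $\nu(\,\cdot\mid A)$ for every set $A$ with $\nu(A)\ge1/2$.
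\end{lemma}

\noindent\textbf{Gaussian comparison}
Let $\E_0$ denote expectation under pure noise, so that $\sqrt n\,\bM$ is a GOE matrix and $\by$ is a standard Gaussian vector. The likelihood ratios of a signal $x$ against pure noise are
\begin{align*}
L(x,\bM)&=\exp\Big(\frac{ns}2\,x^\top\bM x-\frac{ns^2}4|x|^4\Big),\\
L_q(x,\by)&=\exp\Big(s\sqrt{nq}\,\ip{x}{\by}-\frac{ns^2q}2|x|^2\Big).
\end{align*}

\begin{theorem}[Gaussian comparison]\label{t:comp}
Let $q\ge0$, and let $(\mu_j)_{j\in J}$ be arbitrary finite measures on $\cX$, indexed by a set with $\log\#J\le\eps^3n^2$. Then
\[
\E_0\max_{j\in J}\big[L(\cdot,\bM)\,\mu_j\big]_q
\;\le\;e^{C\eps n}\;\E_0\max_{j\in J}\int L_q(x,\by)\,\mu_j(dx),
\]
where $C$ depends only on $s$ and $B$.
\end{theorem}

To interpret the inequality, let $\mu_j$ be a prior distribution multiplied by the payoff of a decision $j$. The expectation on the right is the best expected payoff available from an observation of level $q$. The left side is the best expected payoff available from the matrix, counting only a $q$-pure part of the posterior. The decision may be a record of order $\eps^3n^2$ bits.

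\medskip
\noindent\textbf{Barriers}
If scalar filtering cannot sustain a level $p$, then no low-memory procedure can cross it. This does not require Assumption~\ref{a:weak}.

\begin{theorem}[Barrier]\label{t:bar}
Suppose that Assumption~\ref{a:model} holds. There are $c>0$ and $n_0$, depending only on $s$ and $B$, with the following property. Let $K\ge1$, $\eta\in(0,1]$ and $p\ge2\eta$ satisfy
\begin{equation}\label{e:bar}
\Gamma_K^+(p,q)\le q-\eta\qquad\text{for all }q\ge p-\eta .
\end{equation}
Put $\eps=c\eta^2/K$. If $n\ge n_0$, $\eps\ge n^{-1/4}$ and $S\le\eps^3n^2$, then every $S$-bit procedure satisfies
\[
\PR\Big(\max_{t\le T}\ip{\widehat\bx_t}{\bx_t}^2\ge p\Big)\le T\,e^{-c\eta^2n}\qquad\text{for all }T\ge1.
\]
\end{theorem}

Together with the analysis of the filter, this gives the main result.

\begin{theorem}\label{t:main}
Suppose that Assumptions~\ref{a:model} and~\ref{a:weak} hold, and let $\delta>0$.
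\begin{enumerate}
\item[(a)] There is $c>0$ such that, for all large $n$, every $S$-bit procedure with $S\le cn^2$ satisfies
\[
\PR\Big(\max_{t\le T}\ip{\widehat\bx_t}{\bx_t}^2\ge q_++\delta\Big)\le T\,e^{-cn}\qquad\text{for all }T\ge1.
\]
\item[(b)] If $\kappa(s)>1$, there is $C>0$ such that the filter of Section~\ref{ss:meth}, with $O(n\log^3n)$ bits of total memory, satisfies
\[
\lim_{n\to\infty}\ \inf_{t\ge C\log n}\PR\big(\ip{\widehat\bx_t}{\bx_t}^2\ge q_--\delta\big)=1.
\]
\item[(c)] If $\kappa(s)<1$, then $q_+=0$. If $\kappa(s)>1$, then $q_->0$. Moreover, $q_-=q_+$ for all $s$ outside a countable set.
\end{enumerate}
\end{theorem}

\noindent\textbf{Monitoring}
Suppose now that the signal strength equals $s_0<s$ up to an unknown time $k^*$ and equals $s$ afterwards. An $S$-bit monitor is an $S$-bit procedure whose records include the decision to raise an alarm. Let $\widehat k$ be the alarm time, and let $\PR_\infty$ refer to the model without a change. We impose the false alarm bound
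\begin{equation}\label{e:fa}
\PR_\infty(\widehat k\le T)\le T\,e^{-\beta n}\qquad\text{for all }T\ge1,
\end{equation}
with a constant $\beta>0$. This is the kind of guarantee that an outlying eigenvalue provides above the BBP threshold.

\begin{corollary}\label{c:mon}
Suppose that Assumptions~\ref{a:model} and~\ref{a:weak} hold.
\begin{enumerate}
\item[(a)] Let $\kappa(s_0)<1<\kappa(s)$. There are $\beta,C>0$ and a monitor with $O(n\log^3n)$ bits that satisfies \eqref{e:fa} for large $n$, and for which $\PR(\widehat k\le k^*+C\log n)\to1$ uniformly in $k^*$.
\item[(b)] Let $s_0=0$, $\kappa(s)<1$, $a\in(0,1]$, $\beta>0$ and $k^*\le e^{\beta n/2}$. Every $S$-bit monitor with $S\le n^{2-a}$ that satisfies \eqref{e:fa} has $\PR(\widehat k\le k^*+n^{a/24})\to0$.
\end{enumerate}
\end{corollary}

The exponent in (b) has not been optimized. We do not determine the optimal overlap at $\kappa(s)=1$ or at the exceptional values of $s$ in Theorem~\ref{t:main}(c). The filter uses the value of $s$ and the law of $(\xi_t)_t$.

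\section{Two examples}\label{s:ex}

\subsection{Two drifting communities}

Let $\xi_t\in\{-1,1\}$ be the symmetric Markov chain with $\rho_k=\rho^k$, where $0<\rho<1$. Assumption~\ref{a:weak} covers all $s\le1$, and $\kappa(s)=s^2/(1-\rho^2)$. By Theorem~\ref{t:main}, the communities can be tracked in real time if $s^2+\rho^2>1$, and cannot be tracked if $s^2+\rho^2<1$.

\citet{YSL} show that a spectral estimator based on $N$ whole matrices is correlated with their signals if $s^2\lambda_N>1$, where $\lambda_N$ is the largest eigenvalue of $(\rho^{2|i-j|})_{i,j\le N}$. As $N\to\infty$, we have $\lambda_N\to(1+\rho^2)/(1-\rho^2)$. Consider the region
\[
\frac{1-\rho^2}{1+\rho^2}<s^2<1-\rho^2 .
\]
Here a fixed number of stored matrices suffices to recover the signal. In contrast, keeping $cn^2$ bits from each of exponentially many matrices does not, however these bits are chosen.

\subsection{A sparse signal with a hard phase}

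Let $\xi_t$ equal $\pm b^{-1/2}$ with probability $b/2$ each, and zero otherwise. At each step, let it be resampled with probability $b$. Take $s^2=b$. Then $sB=1$ and $\kappa(s)=1/(2-b)<1$, so $q_+=0$.

On the other hand, $F(1/2)\to1$ as $b\to0$. To see this, estimate $\xi_0$ by thresholding the sum of the last $N=\lceil b^{-1/2}\rceil$ observations, each of which has conditional mean $0$ or $\pm2^{-1/2}$. The signal changes its value in this window with probability at most $2Nb^2$. If it does not, the estimate is wrong with probability $O(e^{-cN})$. The mean squared error is thus $O(Nb+b^{-1}e^{-cN})$, which tends to zero.

For small $b$, state evolution therefore has a fixed point above $1/2$. If the refinement stage is supplied with enough initial observations of level $1/2$, it sustains that level over any fixed horizon, as the proof of Theorem~\ref{t:main}(b) shows. By Theorem~\ref{t:main}(a), no procedure with subquadratic memory reaches this state on its own in subexponential time.

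\newpage
\begin{center}\LARGE\textbf{Supplement}\end{center}

\section{Proofs}\label{s:p}

Constants $C$ may change from line to line. In Sections~\ref{ss:comp} and~\ref{ss:bar} they depend only on $s$ and $B$.

\subsection{Proof of Theorem~\ref{t:comp}}\label{ss:comp}

\noindent\textbf{Constrained copies}
Put $k=\lceil\eps^2n\rceil\le2\eps^2n$ and $\Delta=16B^2/\eps$. Define
\[
D=\Big\{(x^1,\ldots,x^k)\in\cX^k:\ \sum_{a\ne b}\big(\ip{x^a}{x^b}-q\big)^2\le\frac{2k^2\Delta}{n}\Big\},
\qquad
\omega=\I_D\sum_{j\in J}\mu_j^{\otimes k}.
\]
By Markov's inequality, $\nu^{\otimes k}(D)\ge1/2$ for every $q$-pure $\nu$. If $\omega=0$, the left side in the theorem therefore vanishes. We assume from now on that $\omega\ne0$.

Take $\bM$ and $\by$ to be independent, and set
\[
H_1(x)=\frac{ns}2x^\top\bM x,\qquad H_0(x)=s\sqrt{nq}\,\ip{x}{\by},\qquad
H_\tau=\sqrt\tau\,H_1+\sqrt{1-\tau}\,H_0 .
\]
The covariance of the centered Gaussian process $H_\tau$ is
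\[
V_\tau(x,x')=\tau\,\frac{ns^2}2\ip{x}{x'}^2+(1-\tau)\,ns^2q\,\ip{x}{x'},
\]
and its derivative in $\tau$ is
\begin{equation}\label{e:Vdot}
\dot V(x,x')=\frac{ns^2}2\Big\{\big(\ip{x}{x'}-q\big)^2-q^2\Big\}.
\end{equation}
Define
\[
\Phi_\tau=\bigg(\int\exp\Big\{\sum_{a=1}^k\Big(H_\tau(x^a)-\tfrac12V_\tau(x^a,x^a)\Big)\Big\}\,d\omega\bigg)^{1/k}.
\]
The integrand equals $\prod_aL(x^a,\bM)$ at $\tau=1$ and $\prod_aL_q(x^a,\by)$ at $\tau=0$. If $c\nu\le L(\cdot,\bM)\mu_j$ with $\nu$ $q$-pure, then $\Phi_1^k\ge c^k\nu^{\otimes k}(D)\ge c^k/2$. In $\Phi_0$ we may drop the constraint $D$. Hence
\begin{equation}\label{e:ends}
\max_j\big[L(\cdot,\bM)\mu_j\big]_q\le2\Phi_1,\qquad
\Phi_0\le(\#J)^{1/k}\max_j\int L_q(x,\by)\,\mu_j(dx).
\end{equation}

\noindent\textbf{Interpolation}
Let $\langle\cdot\rangle_\tau$ denote the average over two independent $k$-tuples $(x^a)$ and $(\tilde x^a)$, each drawn with probability proportional to the integrand times $\omega$. Gaussian integration by parts gives, for $0<\tau<1$,
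\[
\frac{d}{d\tau}\E_0\Phi_\tau=\frac1{2k}\,\E_0\bigg[\Phi_\tau\Big\langle
\sum_{a\ne b}\dot V(x^a,x^b)-\Big(1-\frac1k\Big)\sum_{a,b}\dot V(x^a,\tilde x^b)\Big\rangle_\tau\bigg].
\]
The terms with $a=b$ are absent from the first sum because they cancel against the derivative of $-\frac12V_\tau(x^a,x^a)$.

Now insert \eqref{e:Vdot}. The constant $-q^2$ drops out, since $k(k-1)=(1-1/k)k^2$. What remains of the second sum consists of squares and enters with a negative sign. What remains of the first sum is bounded by the definition of $D$. Therefore
\[
\frac{d}{d\tau}\E_0\Phi_\tau\le\frac1{2k}\cdot\frac{ns^2}2\cdot\frac{2k^2\Delta}n\;\E_0\Phi_\tau
\le16s^2B^2\eps n\;\E_0\Phi_\tau .
\]
It follows that $\E_0\Phi_1\le e^{16s^2B^2\eps n}\E_0\Phi_0$. Since $(\#J)^{1/k}\le e^{\eps n}$, the theorem follows from \eqref{e:ends}.\qed

\subsection{Proof of Theorem~\ref{t:bar}}\label{ss:bar}

By conditioning on its random numbers, we may assume that the procedure is deterministic. We take $c\le1$, so that $\eta^2\ge\eps\ge n^{-1/4}$ and $K\le n^{1/4}$. In particular, fixed powers of $n$ can be absorbed into $e^{\eps n}$ for $n\ge n_0$. For a unit vector $w$, put
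\[
\capp(w)=\big\{x\in\cX:\ \ip{x}{w}\ge\sqrt{p-\eta}\big\}.
\]

We will study the first time at which the signal falls into one of a short list of caps known to the procedure. Before that time, each matrix can be replaced by an observation of level $p$. After $K-1$ such replacements, \eqref{e:bar} makes it very unlikely that the signal lies in any listed cap.

\medskip
\noindent\textbf{Step 1: One matrix after a scalar past}
Fix $t$. Let $\cS$ be the $\sigma$-algebra generated by the signals and noise matrices up to time $t-K$, and by $\by_{t-K+1}(p),\ldots,\by_{t-1}(p)$. The noise in these scalar observations is independent of everything else. We claim that there is $c_1=c_1(s,B)>0$ such that, if $c$ is small enough,
\begin{equation}\label{e:step1}
\PR\big(\bx_t\in\capp(w)\big)\le e^{-c_1\eta^2n}
\end{equation}
for every unit vector $w$ that is a function of $\cS$ and $\bM_t$.

Condition on $\cS$, and let $\mu$ be the conditional law of $\bx_t$. The conditional probability of the event in \eqref{e:step1} is $\E_0|\lambda|$, where $\lambda=\I_{\capp(w)}L(\cdot,\bM)\mu$. If $\lambda\ne0$, apply Lemma~\ref{l:loc} to $\lambda/|\lambda|$ to obtain $\nu$, $v$ and $q$. Since $\nu$ is supported on $\capp(w)$, we have $p-\eta\le|v|^2\le q\le B^2+1$.

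Put $h=\eta/(32B)$. Let $J$ be an $(h/B)$-net of the unit sphere with $\#J\le(3B/h)^n\le e^{\eps^3n^2}$, and let $j\in J$ be closest to $v/|v|$. By Chebyshev's inequality,
\[
\nu\big(\ip{x}{v/|v|}<|v|-h\big)\le\frac1{\eps nh^2}\le\frac12 .
\]
Also $|v|\ge\sqrt q-n^{-1/2}\ge\sqrt q-h$. Hence the set $A_{q,j}=\{x:\ip{x}{j}\ge\sqrt q-3h\}$ has $\nu$-measure at least $1/2$. By Lemma~\ref{l:loc}, $\nu(\,\cdot\mid A_{q,j})$ is $q$-pure, and so
\[
|\lambda|\le2e^{2B^2\eps n}\big[L(\cdot,\bM)\,\I_{A_{q,j}}\mu\big]_q .
\]
We take the maximum over $j$, sum over the $O(n)$ possible values of $q$, and apply Theorem~\ref{t:comp} for each $q$. After averaging over $\cS$, this gives
\begin{equation}\label{e:step1b}
\PR\big(\bx_t\in\capp(w)\big)\le e^{C\eps n}\max_q\PR\big(\ip{\bx_t}{j_q}\ge\sqrt q-3h\big),
\end{equation}
where $j_q$ is a unit vector determined by $\cS$ and $\by_t(q)$.

Given $\cS$ and $\by_t(q)$, the coordinates of $\bx_t$ are independent. Let $\bar\bx$ be their conditional mean vector. Then $|\bar\bx|^2$ is an average of $n$ i.i.d.\ variables in $[0,B^2]$ with mean $\Gamma_K^+(p,q)\le q-\eta$. By Hoeffding's inequality, outside an event of probability $e^{-\eta^2n/(2B^4)}$,
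\[
|\bar\bx|\le\sqrt{q-\eta/2}\le\sqrt q-\frac{\eta}{8B}=\sqrt q-4h .
\]
The conditional form of Hoeffding's inequality gives $\PR(\ip{\bx_t-\bar\bx}{j_q}\ge h)\le e^{-h^2n/(2B^2)}$. Since $\eps\le c\eta^2$, these two bounds and \eqref{e:step1b} prove \eqref{e:step1}.

\medskip
\noindent\textbf{Step 2: A list of caps}
Put $\theta=c_1\eta^2/4$. Let $\pi_t$ be the conditional law of $\bx_t$ given $(m_{<t},\bM_t)$. We build a list of caps, starting with $\capp(\widehat\bx_t)$ and $\capp(-\widehat\bx_t)$. As long as some cap contains uncovered points of total $\pi_t$-mass at least $e^{-2\theta n}$, we add such a cap to the list. The final list has at most $e^{2\theta n}+2$ members. Let
\[
G_t=G_t(m_{<t},\bM_t)
\]
be the set of points left uncovered, and put $\cG_t=\{\bx_t\in G_t\}$. Since $\cX$ has finitely many subsets, these choices can be made measurably. For sequences $m_{<t}$ of probability zero, we use only the first two caps.

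By construction, $\pi_t(G_t\cap\capp(w))<e^{-2\theta n}$ for every $w$. Suppose that a probability measure $\nu\le e^{3\theta n/2}\pi_t$ is supported on $G_t$ and has mean $v\ne0$. Then $\nu(\capp(v/|v|))\le e^{-\theta n/2}$, so $|v|\le\sqrt{p-\eta}+Be^{-\theta n/2}$. For $n\ge n_0$ it follows that
\begin{equation}\label{e:small}
\lceil n|v|^2\rceil/n\le p .
\end{equation}
This also holds trivially if $v=0$.

\medskip
\noindent\textbf{Step 3: Replacing one matrix}
Fix a time $r$. Let $U$ consist of the entire signal path and of $\bW_1,\ldots,\bW_{r-1}$, so that $U$ determines $m_{<r}$. Let $f(U,j)\in[0,1]$ be any measurable payoff, where $j\in\{0,1\}^S$. We claim that there is a record $m_r'$, depending only on $m_{<r}$ and $\by_r(p)$, such that
\begin{equation}\label{e:step3}
\E\big[f(U,m_r)\,\I_{\cG_r}\big]\le e^{-\theta n}+e^{C\eps n}\,\E f(U,m_r').
\end{equation}

Condition on $m_{<r}$. Let $\mu$ be the conditional law of $\bx_r$, and put
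\[
\mu_j(\{x\})=\E\big[f(U,j)\,\I\{\bx_r=x\}\mid m_{<r}\big]\le\mu(\{x\}).
\]
Write $Z=\int L(x,\bM)\mu(dx)$, so that $\E_0Z=1$ and $\pi_r=L(\cdot,\bM)\mu/Z$. We regard $m_r$ and $G_r$ as functions of $\bM$. The conditional version of the left side of \eqref{e:step3} is then $\E_0|\lambda|$, where
\[
\lambda=\I_{G_r}L(\cdot,\bM)\,\mu_{m_r}\le Z\pi_r .
\]

The event $|\lambda|\le e^{-\theta n}Z$ contributes at most $e^{-\theta n}$. On its complement, apply Lemma~\ref{l:loc} to $\lambda/|\lambda|$. The resulting $\nu$ is supported on $G_r$, and for small $c$ it satisfies $\nu\le e^{(\theta+2B^2\eps)n}\pi_r\le e^{3\theta n/2}\pi_r$. By \eqref{e:small}, it is $q$-pure for some multiple $q$ of $1/n$ with $q\le\min(p,B^2+1)$. Summing over these values of $q$, we get
\[
|\lambda|\le e^{-\theta n}Z+e^{2B^2\eps n}\sum_q\max_j\big[L(\cdot,\bM)\mu_j\big]_q .
\]

Now take $\E_0$ and apply Theorem~\ref{t:comp}. The quantity $\E_0\max_j\int L_q\,d\mu_j$ is the largest expected payoff of a record based on $\by_r(q)$. It is nondecreasing in $q$, because the level of an observation can be lowered by rescaling it and adding noise. Choosing for $m'_r$ an optimal record based on $\by_r(p)$ proves \eqref{e:step3}.

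\medskip
\noindent\textbf{Concluding argument}
Fix $t$ and put $r_0=\max(1,t-K+1)$. For $r_0\le r\le t$, consider the following hybrid procedures. The records before time $r$ are the original ones. For $r\le r'<t$, the record at time $r'$ is an arbitrary function of the earlier records and of $\by_{r'}(p)$. Denote the resulting records by $m'_{<t}$. Let $Q_r$ be the supremum, over all such hybrids, of
\[
\PR\big(\cG_{r_0}\cap\cdots\cap\cG_{r-1}\cap\{\bx_t\notin G_t(m'_{<t},\bM_t)\}\big).
\]
The map $G_t$ is the one defined in Step 2 for the original procedure.

For a hybrid counted in $Q_{r+1}$, this probability has the form $\E[f(U,m_r)\I_{\cG_r}]$. Indeed, the events $\cG_{r_0},\ldots,\cG_{r-1}$ are determined by $U$. The later scalar noise and $\bW_t$ are independent of $(U,\bW_r)$ and can be integrated out. Thus \eqref{e:step3} gives
\[
Q_{r+1}\le e^{-\theta n}+e^{C\eps n}Q_r .
\]
For a hybrid counted in $Q_{r_0}$, the records $m'_{<t}$ are $\cS$-measurable. Applying \eqref{e:step1} to each position in the list yields
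\[
Q_{r_0}\le(e^{2\theta n}+2)\,e^{-4\theta n}\le e^{-\theta n}.
\]
Since $K\eps=c\eta^2$, we conclude for small $c$ that
\[
\PR\big(\cG_{r_0}\cap\cdots\cap\cG_{t-1}\cap\cG_t^c\big)=Q_t\le Ke^{CK\eps n}e^{-\theta n}\le e^{-\theta n/2}.
\]
Splitting according to the first $t$ at which $\cG_t$ fails gives $\PR(\bigcup_{t\le T}\cG_t^c)\le Te^{-\theta n/2}$. On $\cG_t$ we have $\ip{\widehat\bx_t}{\bx_t}^2<p$, because both caps $\capp(\pm\widehat\bx_t)$ are on the list. This proves the theorem.\qed

\subsection{Proof of Theorem~\ref{t:main}}\label{ss:main}

\noindent\textbf{Proof of (a)}
Under Assumption~\ref{a:weak}, Lemma~\ref{l:F}(a) shows that
\begin{equation}\label{e:suff}
\Gamma_K^+(p,p)\le p-2\eta\quad\text{implies}\quad\eqref{e:bar}.
\end{equation}
For $p-\eta\le q\le p$ this follows from monotonicity, and for $q>p$ from the Lipschitz bound. By the definition of $q_+$, there is $p\in(0,q_++\delta)$ with $F(p)<p$. By Lemma~\ref{l:F}(b), the hypothesis of \eqref{e:suff} holds for some fixed $K$ and $\eta\in(0,1]$. Theorem~\ref{t:bar} now gives (a).

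\medskip
\noindent\textbf{Proof of (c)}
Parts (b) and (c) of Lemma~\ref{l:F} show that $F(q)/q\to\kappa(s)$ as $q\downarrow0$. This gives the first two statements. Next, $F(q)=\Psi(s^2q)$ for a function $\Psi$ that does not depend on $s$. Hence
\[
s^2q_-(s)=\inf\{\gamma>0:\Psi(\gamma)\le\gamma/s^2\},\qquad
s^2q_+(s)=\inf\{\gamma>0:\Psi(\gamma)<\gamma/s^2\}.
\]
For $s<s'$, it follows that $s^2q_+(s)\le s'^2q_-(s')$. The open intervals $(s^2q_-(s),s^2q_+(s))$ are thus disjoint, and at most countably many of them are nonempty.

\medskip
\noindent\textbf{Proof of (b): Preliminaries}
We may assume that $\delta<q_-$. By stationarity, it is enough to study the runs started at time one. Constants may now depend on $s$, $\delta$ and the law of $(\xi_t)_t$.

There is a fixed $K$ such that
\begin{equation}\label{e:K}
\Gamma_K^-(q,q)>q\qquad\text{for }0<q\le q_--\delta/2 .
\end{equation}
Near zero, this follows from Lemma~\ref{l:F}(c) and $\kappa(s)>1$. On the remaining compact interval, it follows from $F(q)>q$, continuity of $\Gamma_K^-$ and the monotone convergence in Lemma~\ref{l:F}(b).

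Suppose that a run multiplies $\bM_t$ by adaptively chosen orthonormal vectors $\bu_{t,1},\bu_{t,2},\ldots$, and write $\alpha_{t,l}=\ip{\bu_{t,l}}{\bx_t}$. By Lemma~\ref{l:cond} below,
\begin{equation}\label{e:query}
\Pi_{t,l}\bM_t\bu_{t,l}=\Pi_{t,l}\big(s\,\alpha_{t,l}\,\bx_t+\bg_{t,l}/\sqrt n\big).
\end{equation}
Here $\bg_{t,l}$ is a standard Gaussian vector. It is independent of the signal path, of the earlier vectors $\bg$, and of the history of the run up to the choice of $\bu_{t,l}$.

Between time points, stored coordinates are truncated to $[-n,n]$ and rounded to multiples of $n^{-2}$. The resulting errors are absorbed by the error terms below. An operation that is undefined, such as a division by zero, returns an arbitrary value.

\medskip
\noindent\textbf{Acquisition}
Recall \eqref{e:sigma}, and put $c_k=\sigma^{-1}\rho_k^2\sum_{l=1}^{\ell_0}s^{2l}$ for $1\le k\le K_0$. Since $\sum_kc_k=\sigma>1$, there is $\Lambda>1$ with $\sum_kc_k\Lambda^{-k}=1$. Set
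\[
\alpha_t=\alpha_{t,1},\qquad D_n=(\log\log n)^{1/3},\qquad a_t=D_n\Lambda^t/\sqrt n,\qquad d_t=t\sqrt{D_n}.
\]
Let $t_0=O(\log n)$ be the last time with $a_t\le a_*$, where $a_*>0$ is a small constant chosen below. Acquisition ends at time $t_0$.

By Hoeffding's inequality, with probability tending to one,
\begin{equation}\label{e:gram}
\big|\ip{\bx_t}{\bx_{t'}}-\rho_{|t-t'|}\big|\le n^{-1/3}\qquad\text{for all }1\le t,t'\le t_0 .
\end{equation}
Given such a signal, a run satisfies $a_t\le\alpha_t\le2a_t$ for all $t\le K_0$ with probability at least $e^{-CD_n^2}$. Since $e^{-CD_n^2}\log n\to\infty$, one of the $\lceil\log n\rceil$ runs does so with probability tending to one. Its identity is independent of the noise matrices. We follow this run.

With probability at least $1-C\sum_te^{-cd_t^2}\to1$, the following holds for all $t\le t_0$ and $l\le\ell_0$. The length of $\bg_{t,l}$ differs from $\sqrt n$ by at most $d_t$. Its components along the following boundedly many directions are at most $d_t$ in absolute value:
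\begin{itemize}
\item the vectors $\bu_{t,1},\ldots,\bu_{t,l}$;
\item the signals $\bx_{t'}$ with $|t'-t|\le K_0$;
\item the earlier vectors $\bg_{t',l'}$ with $t-t'\le K_0$.
\end{itemize}

Put $e_t=\alpha_t^2+d_t/\sqrt n$, and note that $n^{-1/3}|\alpha_t|\le e_t$. As long as $e_t$ is small, induction on $l$ gives
\begin{equation}\label{e:u}
\alpha_{t,l}=s^{l-1}\alpha_t+O(e_t),\qquad
\bu_{t,l+1}=s^l\alpha_t\,\bx_t+\bg_{t,l}/\sqrt n+O(e_t),
\end{equation}
where vector errors are measured in norm. Indeed, removing $\Pi_{t,l}$ on the right of \eqref{e:query} changes the vector by $O(\max_{i\le l}\alpha_{t,i}^2+d_t/\sqrt n)=O(e_t)$. The vector has length $1+O(e_t)$, so normalization has an effect of the same order. Taking the inner product with $\bx_t$ then gives $\alpha_{t,l+1}$.

Let $\bar e_t=\max_{1\le k\le K_0}e_{t-k}$. By \eqref{e:u} and \eqref{e:gram}, the double sum in \eqref{e:lanczos} has length $\sigma+O(\bar e_t)$. Its inner product with $\bx_t$ is $\sum_{k,l}\rho_k^2s^{2l}\alpha_{t-k}+O(\bar e_t)$. Hence $\alpha_t=\sum_kc_k\alpha_{t-k}+O(\bar e_t)$. If all earlier ratios $\alpha_{t'}/a_{t'}$ lie in $[1/2,3]$, this reads
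\[
\frac{\alpha_t}{a_t}=\sum_{k=1}^{K_0}c_k\Lambda^{-k}\,\frac{\alpha_{t-k}}{a_{t-k}}
+O\Big(a_t+\frac{t\Lambda^{-t}}{\sqrt{D_n}}\Big).
\]
The main term is a convex combination of earlier ratios. The errors up to time $t_0$ sum to $O(a_*+D_n^{-1/2})$, which is at most $1/2$ for small $a_*$ and large $n$. By induction, with probability tending to one,
\begin{equation}\label{e:acq}
a_t/2\le\alpha_t\le3a_t\qquad\text{for all }t\le t_0 .
\end{equation}

\noindent\textbf{Initial observations}
We say that the run \emph{holds level $q$ at time $t$} if it has computed a vector within distance $o_P(\sqrt n)$ of $s\sqrt{nq}\,\bx_t+\bz_t$. Here the $\bz_t$ are standard Gaussian vectors, independent across time and independent of the signal. A level can always be lowered by rescaling and adding noise.

Put $\alpha_*=a_*\Lambda^{-K}/4$. By \eqref{e:acq}, $\alpha_t\ge2\alpha_*$ for $t_0-K<t\le t_0$. For these times,
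\[
\sqrt n\,\bM_t\bu_{t,1}=s\sqrt n\,\alpha_t\bx_t+\bg_{t,1}+O_P(1),\qquad
\widehat\alpha_t:=\big(\bu_{t,1}^\top\bM_t\bu_{t,1}/s\big)^{1/2}=\alpha_t+o_P(1).
\]
The run multiplies the first vector by $\alpha_*/\widehat\alpha_t$ and adds independent Gaussian noise of variance $1-\alpha_*^2/\widehat\alpha_t^2$. Replacing $\widehat\alpha_t$ by $\alpha_t$ changes the result by $o_P(\sqrt n)$. After this replacement the total noise is standard Gaussian given the signal and the past, because $\alpha_t$ is determined before $\bg_{t,1}$. The run thus holds level $\alpha_*^2$ at $K$ consecutive times.

\medskip
\noindent\textbf{Refinement}
Suppose that the run holds level $q$ at the $K-1$ times before $t$, and that $q':=\Gamma_K^-(q,q)>q$. We show that it can hold level $q'$ at time $t$.

First consider the scalar problem, and let $\mathcal Y$ denote its $K-1$ past observations. Set $f_0=b_0=0$. With independent standard normal variables $g_l$, define recursively
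\[
f_l=\E\big[\xi_t\mid\mathcal Y,y^{(1)},\ldots,y^{(l-1)}\big],\qquad b_l=\E f_l^2,\qquad
y^{(l)}=s\,w_l\,\xi_t+g_l,
\]
where $w_l=\sqrt{b_l-b_{l-1}}$. The martingale increments $f_l-f_{l-1}$ are orthogonal, and
\[
\E(f_l-f_{l-1})^2=\E\big[(f_l-f_{l-1})\,\xi_t\big]=w_l^2 .
\]
The combination $b_l^{-1/2}\sum_{i\le l}w_iy^{(i)}$ is a sufficient statistic for $y^{(1)},\ldots,y^{(l)}$, and it is an observation of level $b_l$. Therefore $b_{l+1}=\Gamma_K^-(q,b_l)$.

By Lemma~\ref{l:F}(a) and Assumption~\ref{a:weak}, we have $b_{l+1}-b_l\ge q'-q$ if $b_l\le q$, and $b_{l+1}\ge q'$ if $b_l\ge q$. So there is a first index $\ell$ with $b_\ell\ge q'$, and $w_1,\ldots,w_\ell$ are positive.

The run imitates this recursion. At step $l\le\ell$, it evaluates $f_l-f_{l-1}$ coordinatewise on the vectors computed so far. It orthonormalizes the result against $\bu_{t,1},\ldots,\bu_{t,l-1}$ to obtain $\bu_{t,l}$, and computes
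\[
\widehat\by^{(l)}=\sqrt n\,\Big(\Pi_{t,l}\bM_t\bu_{t,l}+s\,w_l\sum_{i\le l}w_i\,\bu_{t,i}\Big).
\]
We claim that
\begin{equation}\label{e:se}
\alpha_{t,l}=w_l+o_P(1),\qquad \widehat\by^{(l)}=s\sqrt n\,w_l\,\bx_t+\bg_{t,l}+o_P(\sqrt n).
\end{equation}

Assume this for all indices below $l$. The functions $f_i$ are Lipschitz, since their partial derivatives are constant multiples of posterior covariances of bounded variables. Up to an error $o_P(\sqrt n)$, we may thus evaluate them on the exact Gaussian observations. These have i.i.d.\ coordinates, jointly with the signal. The law of large numbers and the orthogonality of the increments give the first statement in \eqref{e:se}. The second follows from \eqref{e:query}, because
\[
\bx_t-\Pi_{t,l}\bx_t=\sum_{i\le l}\alpha_{t,i}\bu_{t,i},\qquad |\bg_{t,l}-\Pi_{t,l}\bg_{t,l}|=O_P(1).
\]

By \eqref{e:se}, the run holds level $b_\ell\ge q'$ at time $t$. Moreover, the normalized vector of values of $f_\ell$ has overlap $b_\ell+o_P(1)$ with $\bx_t$. Repeating the construction at $K$ consecutive times raises the level of the whole window from $q$ to $q'$. By \eqref{e:K} and continuity, a bounded number of such rounds takes the level from $\alpha_*^2$ above $q_--\delta/2$. The run ends at a deterministic time $t_1=t_0+O(1)$ and proposes its last normalized vector.

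\medskip
\noindent\textbf{Validation}
At time $t_1$, generate an independent GOE matrix $\bW'$. For a small constant $\varsigma>0$, form
\[
\bM'=\sqrt{1-\varsigma}\,\bM_{t_1}+\sqrt{\varsigma/n}\,\bW',\qquad
\bM''=\sqrt\varsigma\,\bM_{t_1}-\sqrt{(1-\varsigma)/n}\,\bW'.
\]
These matrices have independent noise and signal strengths $s\sqrt{1-\varsigma}$ and $s\sqrt\varsigma$. All runs perform their last step with $\bM'$ and its signal strength. By continuity, this lowers the final value of $b_\ell$ by less than $\delta/4$ if $\varsigma$ is small.

The proposed vectors $\bu$ are independent of the noise in $\bM''$. Hence
\[
\bu^\top\bM''\bu=s\sqrt\varsigma\,\ip{\bu}{\bx_{t_1}}^2+o_P(1),
\]
uniformly over the $\lceil\log n\rceil$ runs. The vector maximizing the left side has overlap at least $q_--\delta$ with probability tending to one. This proves (b).\qed

\subsection{Proof of Corollary~\ref{c:mon}}

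\noindent\textbf{Proof of (a)}
At every time point, start $\lceil\log n\rceil$ acquisition runs designed for the strength $s$. A run that ends at time $t$ provides a vector $\bu=\bu_{t,1}$ that was computed before $\bM_t$ arrived. Put $\alpha=a_*/(2\Lambda)$. Raise the alarm if $\bu^\top\bM_t\bu\ge s\alpha^2/2$ for one of these vectors. The noise part of this statistic is $N(0,2/n)$.

Suppose there is no change. If $s_0>0$, apply Theorem~\ref{t:main}(a) and (c), with strength $s_0$, to each of the $\lceil\log n\rceil$ sequences of final vectors. All their overlaps up to time $T$ are below $\alpha^2/4$, except with probability $\lceil\log n\rceil Te^{-cn}$. In that case, and also if $s_0=0$, an alarm requires a noise term of at least $s\alpha^2/4$. A union bound gives \eqref{e:fa}.

If there is a change, consider the runs started at time $k^*+1$. By \eqref{e:acq}, one of them ends with overlap at least $\alpha^2$, with probability tending to one. It then triggers the alarm by time $k^*+t_0$, again with probability tending to one.

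\medskip
\noindent\textbf{Proof of (b)}
The matrices up to time $k^*$ are pure noise. We treat them as part of the random numbers of the monitor, on which we condition.

Put $p=n^{-a/12}$, $\eta=(1-\kappa(s))p/4$ and $K=\lceil C\log(1/p)\rceil$. By Lemma~\ref{l:F}(c) and \eqref{e:suff}, condition \eqref{e:bar} holds for large $n$. Moreover, $\eps=c\eta^2/K\ge n^{-a/4}$, so $S\le\eps^3n^2$. Theorem~\ref{t:bar} shows that every unit vector $w$ determined by $(m_{<t},\bM_t)$ satisfies
\begin{equation}\label{e:2p}
\E\ip{w}{\bx_t}^2\le2p,\qquad k^*<t\le k^*+n .
\end{equation}
Let $\Sigma_t=\E[\bx_t\bx_t^\top\mid m_{<t},\bM_t]$. It has trace at most $B^2$. Applying \eqref{e:2p} to its leading eigenvector gives $\E\|\Sigma_t\|_F^2\le2B^2p$.

Given $m_{<t}$, the density of $\bM_t$ with respect to pure noise is $Z=\int L(x,\bM)\mu(dx)$, where $\mu$ is the conditional law of $\bx_t$. Under pure noise, $\sqrt{n/2}\,\bM$ is standard Gaussian for the Frobenius inner product. In this variable, the gradient of $\log Z$ is $s\sqrt{n/2}\,\Sigma_t$. The Gaussian logarithmic Sobolev inequality states that
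\[
\E_0[Z\log Z]\le\tfrac12\,\E_0\big[Z\,|\nabla\log Z|^2\big].
\]
It thus bounds the average Kullback--Leibler divergence at time $t$ by $ns^2B^2p/2$.

By the chain rule and data processing, the law of the records up to time $k^*+n^{a/24}$ has divergence $O(n^{1-a/24})$ from their law under $\PR_\infty$. This remains true after averaging over the random numbers. The event $A=\{\widehat k\le k^*+n^{a/24}\}$ satisfies $\PR_\infty(A)\le e^{-\beta n/3}$ for large $n$, by \eqref{e:fa}. Data processing applied to $\I_A$ gives
\[
\PR(A)\le\frac{O(n^{1-a/24})+\log2}{\beta n/3}\to0 .
\]
This proves (b).\qed

\subsection{Proofs of Lemmas~\ref{l:F} and~\ref{l:loc}}

\noindent{\sc Proof of Lemma~\ref{l:F}:}
Suppose that the variables $\xi_t$, for $t$ in a finite set $\mathcal T$, are observed at level $q$. Let $\cS$ be further information that is independent of the noise in these observations. Then
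\begin{equation}\label{e:deriv}
\frac{d}{dq}\,\E\Big[\E[\xi_K\mid\cS,y(q)]^2\Big]
=s^2\sum_{t\in\mathcal T}\E\Big[\Cov\big(\xi_K,\xi_t\mid\cS,y(q)\big)^2\Big].
\end{equation}
This standard identity is It\^o's isometry for the filtering equation \citep[Chapter~8]{LS}. Indeed, realize the observations as $sq\,\xi_t+\beta_t(q)$ with independent Brownian motions $\beta_t$. The posterior mean is then a martingale in $q$. Its differential is $s\sum_t\Cov(\xi_K,\xi_t\mid\cdot)\,d\bar\beta_t$, where the $\bar\beta_t$ are the innovation Brownian motions.

(a) Continuity follows from Bayes' formula and dominated convergence. For the two inequalities, use \eqref{e:deriv} with $\mathcal T=\{K\}$, together with $\E[\Var(\xi_K\mid\cdot)^2]\le B^2\,\E\xi_K^2=B^2$.

(b) The first statement follows from stationarity and martingale convergence. Observations at times $t\le0$ are functions of $\xi_{\le0}$ and independent noise, so $\Gamma_K^+(q,q)\ge F(q)$.

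For the converse, we use an entropy argument in the spirit of \citet{COC} and \citet{vH}. Write $y_t=y_t(q)$. Let $I$ and $H$ denote mutual information and entropy. Since $\mathcal A$ is finite,
\begin{align*}
\sum_{K=1}^NI(\xi_{\le0};y_K\mid y_1,\ldots,y_{K-1})
&\le I(\xi_{\le0};\xi_1,\ldots,\xi_N)\\
&=H(\xi_1,\ldots,\xi_N)-NH(\xi_1\mid\xi_{\le0})=o(N).
\end{align*}
The summands therefore tend to zero along a subsequence.

Let $P_K^-$ be the conditional law of $\xi_K$ given $y_1,\ldots,y_{K-1}$. Let $P_K^+$ be its conditional law when $\xi_{\le0}$ is given as well. By Pinsker's inequality, the expected total variation distance between the two corresponding laws of $y_K$ tends to zero along the subsequence. Since $q>0$, the Gaussian densities centered at the points of $s\sqrt q\,\mathcal A$ are linearly independent. Hence $\E\|P_K^+-P_K^-\|_{TV}\to0$ along the subsequence.

Let $e(P)$ be the minimal mean squared error for estimating a variable with law $P$ on $\mathcal A$ from one observation of level $q$. This function is Lipschitz in total variation. Thus $\Gamma_K^+(q,q)-\Gamma_K^-(q,q)=\E[e(P_K^-)-e(P_K^+)]$ tends to zero along the subsequence, which proves (b).

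(c) Use \eqref{e:deriv} with $\mathcal T=\{1,\ldots,K\}$. Given $\cS$, the mutual information between $(\xi_1,\ldots,\xi_K)$ and the observations is at most $CKq$. By Pinsker's inequality, removing $y(q)$ from the conditioning changes the right side of \eqref{e:deriv} by at most $CK^{3/2}\sqrt q$. Taking $\cS$ trivial and integrating in $q$ gives the first statement.

For the second, take $\cS=\sigma(\xi_{\le0})$ and put $\phi_K=\phi(\lfloor K/2\rfloor)$. Mixing gives $|\E[\xi_K\mid\cS]|\le C\phi_K$ and
\[
\Cov(\xi_K,\xi_t\mid\cS)=
\begin{cases}\rho_{K-t}+O(\phi_K),&t>K/2,\\ O(\phi_K),&t\le K/2.\end{cases}
\]
In the second case, we first condition on $\xi_{\le t}$. Integrating \eqref{e:deriv} yields
\[
\Gamma_K^+(q,q)\le\kappa(s)\,q+C\big(\phi_K^2+qK\phi_K+q^{3/2}K^{3/2}\big).
\]
For $K=\lceil C\log(1/q)\rceil$ with $C$ large, we have $\phi_K\le q$, and the error term is $o(q)$.\qed

\medskip
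\noindent{\sc Proof of Lemma~\ref{l:loc}:}
The function
\[
h\mapsto\log\int e^{n\ip{h}{x}}\,\pi(dx)-\frac{n|h|^2}{2\eps}
\]
attains its maximum on $\R^n$. Let $h$ be a maximizer, and let $\nu(dx)\propto e^{n\ip{h}{x}}\pi(dx)$. Denote the mean and covariance matrix of $\nu$ by $v$ and $\Sigma$.

The first order condition is $h=\eps v$. Hence $|\ip{h}{x}|\le\eps B^2$ on $\cX$, which gives $\nu\le e^{2B^2\eps n}\pi$. The second order condition is $\|\Sigma\|\le1/(\eps n)$.

Under $\nu\otimes\nu$, the variable $\ip{x}{x'}$ has mean $|v|^2$ and variance
\[
\operatorname{tr}\Sigma^2+2v^\top\Sigma v\le\frac{3B^2}{\eps n},
\]
because $\operatorname{tr}\Sigma\le B^2$. Since $0\le q-|v|^2\le1/n$, the integral in \eqref{e:pure} is at most $4B^2/(\eps n)$. Conditioning on a set of measure at least $1/2$ increases it by a factor of at most four.\qed

\subsection{An auxiliary lemma}

The following form of Gaussian conditioning is well known, see \citet{Bo} and \citet{SER}.

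\begin{lemma}\label{l:cond}
Let $\bW$ be a GOE matrix that is independent of a $\sigma$-algebra $\cF_0$. Let $\bu_1,\ldots,\bu_\ell$ be orthonormal, and suppose that $\bu_l$ is measurable with respect to $\cF_{l-1}=\sigma(\cF_0,\bW\bu_1,\ldots,\bW\bu_{l-1})$. Let $\Pi_l$ project onto the orthogonal complement of $\bu_1,\ldots,\bu_l$. On an enlarged probability space, there are standard Gaussian vectors $\bg_l$ such that $\Pi_l\bW\bu_l=\Pi_l\bg_l$, and $\bg_l$ is independent of $(\cF_{l-1},\bg_1,\ldots,\bg_{l-1})$.
\end{lemma}

\begin{proof}
Condition on $\cF_0$. By orthogonal invariance, $\bu_1^\top\bW\bu_1$, $\Pi_1\bW\bu_1$ and $\Pi_1\bW\Pi_1$ are independent. The second is a standard Gaussian vector in the range of $\Pi_1$, and the third is a GOE matrix on that space. Adding an independent Gaussian component along $\bu_1$ to the second gives $\bg_1$. Now repeat the argument with $\Pi_1\bW\Pi_1$, each time filling in all missing components with independent Gaussian variables.
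\end{proof}

\end{document}
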